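\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newcommand\cl{\operatorname{cl}}
\newcommand\Prob{\operatorname{Prob}}
\newcommand\malg{\mathfrak{A}}
\newcommand\calC{\mathcal{C}}
\newcommand\PFA{\mathsf{PFA}}
\newcommand\MA{\mathsf{MA}}
\newcommand\ZFC{\mathsf{ZFC}}
\newcommand\orpr[2]{\langle{#1},{#2}\rangle}
\newcommand\sdiff{\mathbin{\triangle}}
\newcommand\restr{\mathbin{\upharpoonright}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Luzin families and measures on Rosenthal compacta}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Every Radon measure on a Rosenthal compactum is countably determined.
Under $\MA(\aleph_1)$ every Radon measure on a first-countable compact space
is uniformly regular.
\end{abstract}

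\maketitle

\section*{Introduction}

A Radon measure is countably determined if one countable family of closed sets
suffices to approximate all open sets, in measure, from the inside.
The notion comes from Pol's paper~\cite{Pol}, and Pol asked whether every
Radon measure on a Rosenthal compactum has this property, see~\cite{MP}.

Bourgain and Todor\v{c}evi\'c obtained the weaker conclusion that these
measures are of countable type, see~\cite{T99} and~\cite{MP}.
The best partial answer that we know of is due to Marciszewski and
Plebanek~\cite{MP}: the answer is positive for compacta that can be
represented by functions with only countably many discontinuities.

A companion question, which goes back to Fremlin~\cite{F84}, is whether
$\MA(\aleph_1)$ implies that Radon measures on first-countable compact spaces
have the stronger property of uniform regularity.
Plebanek~\cite{Pl} showed this conclusion to be consistent, see also
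\cite[\S533]{F5}, but his hypotheses include the existence of a non-null set
of reals of size~$\aleph_1$, which contradicts~$\MA(\aleph_1)$.
In Section~\ref{sec:MA} we give a positive answer and identify the exact
set-theoretic assumption that is needed.

Section~\ref{sec:main} contains the main result: the answer to Pol's question
is positive, in~$\ZFC$.

The use of an elementary chain in Section~\ref{sec:MA} is taken from the
paper~\cite{DH}, where Dow and Hart
show that under~$\PFA$ a compact space without converging
$\omega_1$-sequences is first-countable.
They use a chain of elementary substructures to turn the failure of a
countability property into a family of pairs of sets that is not
$\sigma$-separated.
A theorem of Todor\v{c}evi\'c provides a Luzin-type subfamily, no large part
of which can be separated, and that subfamily produces a sequence which the
space cannot contain.
Our proofs resemble parts of this argument, modulo null sets.
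In Section~\ref{sec:MA} the pairs come from an elementary chain.
In Section~\ref{sec:main} they form a Borel family, so that, as for the
analytic gaps of~\cite{T96}, the Baire category theorem can take the place of
the forcing axiom.
The additional ingredient there is a Fubini-type theorem,
Lemma~\ref{lemma:fubini}.

The last step of the main proof is the construction of an independent
sequence, as in Rosenthal's work~\cite{R}.
That a failure of approximation in measure can lead to independence was seen
before by Adams and Nobel~\cite{AN} and van Handel~\cite{vH} for
Vapnik--Chervonenkis and Glivenko--Cantelli classes, and in~\cite{FGJO} for the
translates of a set whose boundary has positive measure.

\section{Some preliminaries}

We fix our terminology and state the known results on which the proofs depend.
All spaces are Hausdorff.
For the standard facts on Borel and analytic sets we refer to~\cite{Ke}.

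\subsection*{Measures}

A \emph{measure} on a compact space~$K$ is a Radon probability measure, and
$\Prob(K)$ is the space of all of these, with the weak$^*$ topology.

The measure algebra~$\malg$ of a measure~$\mu$ is a complete Boolean algebra
in which every supremum is attained by a countable subfamily.
It is also a complete metric space, with distance $\mu(a\sdiff b)$.
If this space is separable then $\mu$~has \emph{countable type}.
We write $[E]$ for the class of a Borel set~$E$.
The \emph{support}~$C(c)$ of $c\in\malg$ is the complement of the union of
all open sets~$O$ with $c\wedge[O]=0$.
Because $\mu$~is Radon we have $c\le[C(c)]$.

The measure~$\mu$ is \emph{countably determined} if there is a countable
family~$\calC$ of closed sets such that
$$
\mu(O)=\sup\{\mu(C):C\in\calC,\ C\subseteq O\}
$$
for every open set~$O$.
It is \emph{uniformly regular} if there is a continuous map~$g$ from~$K$ to a
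metrizable space such that $\mu\bigl(g^{-1}[g[F]]\bigr)=\mu(F)$ for every
closed set~$F$.
Uniformly regular measures are countably determined, and countably determined
measures have countable type.
By~\cite{Pol} a uniformly regular measure is a $G_\delta$-point of~$\Prob(K)$.

\subsection*{Rosenthal compacta}

A \emph{Rosenthal compactum} is a set of functions of the first Baire class on
a Polish space~$P$ that is compact in the topology of pointwise convergence.
After composing with a homeomorphism of~$\mathbb{R}$ onto~$(0,1)$ we may take
it to be a subset of~$[0,1]^P$.
We need three facts about such a set~$K$.
\begin{itemize}
\item[(R1)] $K$ is sequentially compact, see~\cite{R}.
\item[(R2)] The closed convex hull of~$K$ in~$[0,1]^P$ consists of functions
            of the first Baire class, so it is a Rosenthal compactum too,
            see~\cite{BFT}.
\item[(R3)] Every measure on~$K$ has countable type, see~\cite{T99}
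            and~\cite{MP}.
\end{itemize}
A point mass at a point that is not a~$G_\delta$ is not uniformly regular.
Since Rosenthal compacta can have such points, uniform regularity is too much
to ask for in Pol's question.

\subsection*{Families of pairs}

Let $\{\orpr{a_p}{b_p}:p\in P\}$ be a family of pairs of elements of~$\malg$.
A subset~$Q$ of~$P$ is \emph{$\varepsilon$-separated} if there is a
$c\in\malg$ such that
$$
\mu(a_p\setminus c)\le\varepsilon
\quad\text{and}\quad
c\wedge b_p=0
\qquad\text{for all }p\in Q.
$$
The family is \emph{$\sigma$-separated} if, for every $\varepsilon>0$, the
set~$P$ is a union of countably many $\varepsilon$-separated sets.
We abbreviate
$$
a(Q)=\sup\{a_p:p\in Q\}
\quad\text{and}\quad
b(Q)=\sup\{b_p:p\in Q\}.
$$

\section{$\MA$ is enough}
\label{sec:MA}

One says that $\omega_1$ is a \emph{precaliber of measure algebras} if every
$\omega_1$-sequence of non-zero elements of a measure algebra has an
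uncountable subsequence all of whose finite meets are non-zero.
This follows from~$\MA(\aleph_1)$, because measure algebras are~ccc.

\begin{theorem}\label{thm:first}
All measures on first-countable compact spaces are uniformly regular if and
only if $\omega_1$ is a precaliber of measure algebras.
\end{theorem}

\begin{proof}
Necessity is known.
Kunen and van Mill~\cite{KvM} proved that if $\omega_1$ is not a precaliber of
measure algebras then some first-countable compact space carries a measure
that is not of countable type.

For sufficiency let $K$ be compact and first-countable, and suppose that $\mu$
is a measure on~$K$ that is not uniformly regular.
Take an increasing sequence $\langle M_\alpha:\alpha\in\omega_1\rangle$ of
countable elementary substructures of a sufficiently large~$H(\theta)$, with
$K,\mu\in M_0$ and $M_\alpha\in M_{\alpha+1}$, and let $M$ be its union.
Let $g_\alpha$ be the diagonal map of the countably many continuous
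real-valued functions on~$K$ that belong to~$M_\alpha$.

As $g_\alpha$ does not witness uniform regularity there is a closed
set~$F_\alpha$ such that $g_\alpha^{-1}[g_\alpha[F_\alpha]]\setminus F_\alpha$
has positive measure.
This difference contains a non-empty compact set~$S_\alpha$ all of whose
non-empty relatively open subsets have positive measure.
We choose the pair $\orpr{S_\alpha}{F_\alpha}$ in~$M_{\alpha+1}$.

Let $I$ be an uncountable subset of~$\omega_1$ such that
$\{S_\alpha:\alpha\in I\}$ has the finite intersection property.
Each of the finite intersections is a non-empty member of~$M$, so it contains
a point of~$M$.
By compactness there is a point
$$
x\in\bigcap_{\alpha\in I}\cl(S_\alpha\cap M).
$$
For $\alpha\in I$ we have $x\in S_\alpha$, and hence $x\notin F_\alpha$.

We show that the $F_\alpha$ nevertheless converge to~$x$ in a weak sense:
every open neighbourhood~$U$ of~$x$ meets $F_\alpha$ for all but countably
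many $\alpha\in I$.
Let $V_\delta$ be the union of all sets of the form $\{f>0\}$ that are
contained in~$U$, where $f$ is a continuous function in~$M_\delta$, and let
$V=\bigcup_{\delta\in\omega_1}V_\delta$.
Because $\mu$ is Radon there is a~$\delta$ with $\mu(V\setminus V_\delta)=0$.

Let $\alpha\in I$ with $\alpha\ge\delta$, and take a point~$y$ in
$U\cap S_\alpha\cap M$.
By elementarity $M$ contains a sequence of continuous functions~$f_n$ such
that the sets $\{f_n>0\}$ form a local base at~$y$.
Therefore $y\in V$, and so $\mu(S_\alpha\cap V)>0$.
It follows that there is a point~$z$ in $S_\alpha\cap V_\delta$, say $f(z)>0$,
where $f\in M_\delta$ and $\{f>0\}\subseteq U$.
There is a $z'\in F_\alpha$ with $g_\alpha(z')=g_\alpha(z)$.
Then $f(z')=f(z)>0$, and $z'\in U\cap F_\alpha$, as required.

Apply this to the members of a countable local base at~$x$.
We find an $\alpha\in I$ such that the closed set~$F_\alpha$ meets all of
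them, which contradicts $x\notin F_\alpha$.
\end{proof}

In particular $\MA(\aleph_1)$ implies that $\Prob(K)$ is first-countable
whenever $K$~is.
Together with the theorem of Dow and Hart this shows that, under~$\PFA$, if
$\Prob(K)$ contains a non-trivial converging $\omega_1$-sequence then so
does~$K$.

\section{The main result}
\label{sec:main}

No extra set-theoretic assumptions are made in this section.

\begin{theorem}\label{thm:main}
Every measure on a Rosenthal compactum is countably determined.
\end{theorem}

The same then holds for continuous images of Rosenthal compacta: lift the
measure, and take the images of the members of the countable family.

The proof takes up the rest of the paper.
We fix a Rosenthal compactum $K\subseteq[0,1]^P$ and a measure~$\mu$ on~$K$
that is not countably determined, and we let $L$ be the closed convex hull
of~$K$.
Our goal is a sequence in~$L$ without a convergent subsequence, which is
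impossible by (R1) and~(R2).

\begin{lemma}\label{lemma:pairs}
We may assume that there are rational numbers $r<s$ such that the pairs
$$
a_p=\bigl[\{f\in K:f(p)>s\}\bigr],\qquad
b_p=\bigl[\{f\in K:f(p)<r\}\bigr]
\qquad(p\in P)
$$
form a family that is not $\sigma$-separated.
\end{lemma}

\begin{proof}
The map $f\mapsto 1-f$ reverses the order of the values, so it suffices to
show that the families of pairs $\orpr{a_p}{b_p}$ and $\orpr{b_p}{a_p}$ cannot
be $\sigma$-separated for all rational $r<s$.
Suppose they are.
Countably many elements~$c$ of~$\malg$ witness this for all $r$, $s$ and all
rational~$\varepsilon$.
Let $\calC$ be the lattice of closed sets generated by their supports.

Consider an open set $O=\{f:f(p)>t\}$ and a rational $\varepsilon>0$.
Choose $r$ and~$s$ with $t<r<s$ and $\mu([O]\setminus a_p)\le\varepsilon$, and
then one of our elements~$c$ with $\mu(a_p\setminus c)\le\varepsilon$ and
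$c\wedge b_p=0$.
The support~$C(c)$ misses the open set $\{f:f(p)<r\}$.
Hence $C(c)\subseteq O$, and $\mu(O\setminus C(c))\le2\varepsilon$.
The sets $\{f:f(p)<t\}$ are handled in the same way.

Thus $\calC$ approximates every subbasic open set from the inside.
This property passes to finite intersections and finite unions and then,
because $\mu$ is Radon, to all open sets.
So $\mu$ is countably determined, contrary to our assumption.
\end{proof}

We keep $r$, $s$, $a_p$ and~$b_p$ as in the lemma, and we fix an
$\varepsilon>0$ such that $P$ is not a countable union of
$\varepsilon$-separated sets.

Later on we shall choose a typical point first and the parameter~$p$
afterwards.
For that we need representatives of $a_p$ and~$b_p$ that are jointly
measurable and whose vertical sections are controlled by members of~$L$.

\begin{lemma}\label{lemma:borel}
There are a closed subset~$\Omega$ of~$2^\omega$, a measure on~$\Omega$ whose
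measure algebra is identified with~$\malg$, Borel sets
$A,B\subseteq\Omega\times P$, and functions $g_x\in L$, for $x\in\Omega$,
such that
\begin{enumerate}
\item for every~$p$ the sections $A^p$ and~$B^p$ represent $a_p$ and~$b_p$,
\item if $\orpr xp\in A$ then $g_x(p)>s$, and if $\orpr xp\in B$ then
      $g_x(p)<r$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~(R3) there is a sequence of Borel subsets of~$K$ that is dense in~$\malg$.
Let $\pi:K\to2^\omega$ be the diagonal map of their characteristic functions,
and let $\Omega$ be the support of the image measure.
Taking preimages under~$\pi$ is an isomorphism of the measure algebra of the
image measure onto~$\malg$.

For $x\in\Omega$ and $n\in\omega$ the set
$K_{x,n}=\{f:\pi(f)\restr n=x\restr n\}$ has positive measure.
Put
$$
g_{x,n}(p)=\frac1{\mu(K_{x,n})}\int_{K_{x,n}}f(p)\,d\mu(f).
$$
This function is the barycentre of a measure on~$K$, so it belongs to~$L$, and
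by~(R2) it is Borel.
Since it depends on~$x\restr n$ only, the sets
$$
A=\{\orpr xp:\liminf_n g_{x,n}(p)>s\}
\quad\text{and}\quad
B=\{\orpr xp:\limsup_n g_{x,n}(p)<r\}
$$
are Borel.
For fixed~$p$ the martingale convergence theorem gives
$\lim_ng_{\pi(f),n}(p)=f(p)$ for almost all~$f$, which proves~(1).
For~(2) let $g_x$ be a cluster point in~$L$ of the sequence
$\langle g_{x,n}:n\in\omega\rangle$.
\end{proof}

From now on $\mu$ also denotes the measure on~$\Omega$.
By Fubini's theorem the functions $p\mapsto\mu(A^p\sdiff E)$ and
$p\mapsto\mu(B^p\sdiff E)$ are Borel for every Borel set~$E$.
As $\malg$ is separable the maps $p\mapsto a_p$ and $p\mapsto b_p$ are Borel.
We pass to a finer Polish topology on~$P$ that makes both of them continuous.
This changes neither the Borel sets nor the space~$L$.

By a \emph{Polish set} we mean a non-empty subset of~$P$ together with a
Polish topology that contains its subspace topology.
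A Polish set~$Z'$ \emph{refines} a Polish set~$Z$ if $Z'\subseteq Z$ and the
inclusion map is continuous.

The following is our substitute for a Luzin family.
The $a_p$ nearly contain one fixed element, while the $b_p$ from any open part
nearly cover it.

\begin{definition}
Let $d\in\malg$ and $\eta>0$.
A Polish set~$Z$ is \emph{$(d,\eta)$-Luzin} if
\begin{itemize}
\item $\mu(d\setminus a_p)\le\eta$ for every $p\in Z$, and
\item $\mu(d\setminus b(V))\le\eta$ for every non-empty open subset~$V$
      of~$Z$.
\end{itemize}
\end{definition}

The property is preserved if we make $d$ smaller or replace $Z$ by a non-empty
open subset.

\begin{lemma}\label{lemma:local}
Let $Z$ be a Polish set and $\theta>0$.
There are $p\in Z$ and a non-empty open subset~$V$ of~$Z$ such that
$\mu(a_p\sdiff a_q)\le\theta$ for all $q\in V$, and $V$ is
$(a_p\wedge b(V),\theta)$-Luzin.
\end{lemma}

\begin{proof}
Take any $p\in Z$ and an open neighbourhood~$U$ of~$p$ such that
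$\mu(a_p\sdiff a_q)\le\theta$ for $q\in U$.
Among the non-empty open subsets of~$U$ choose~$V$ such that
$\mu(a_p\wedge b(V))$ is within~$\theta$ of the infimum of these numbers.
If $W\subseteq V$ is open and non-empty then $b(W)\le b(V)$, and so
$$
\mu\bigl((a_p\wedge b(V))\setminus b(W)\bigr)
=\mu(a_p\wedge b(V))-\mu(a_p\wedge b(W))\le\theta .
$$
The first condition in the definition holds by the choice of~$U$.
\end{proof}

This has two consequences: Luzin sets exist, and their error can be reduced at
a small cost in~$d$.

\begin{lemma}\label{lemma:exist}
Let $\theta>0$.
\begin{enumerate}
\item There is a $(d,\theta)$-Luzin set for some~$d$ with
      $\mu(d)>\varepsilon-\theta$.
\item If $Z$ is $(d,\eta)$-Luzin then some open subset of~$Z$ is
      $(d',\theta)$-Luzin, where $d'\le d$ and $\mu(d\setminus d')\le2\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For~(1) let $G$ be the union of all open subsets of~$P$ that are countable
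unions of $\varepsilon$-separated sets.
Then $G$ is such a union itself.
Hence $Z=P\setminus G$ is non-empty, and no non-empty relatively open subset
of~$Z$ is $\varepsilon$-separated.
Take $p$ and~$V$ as in Lemma~\ref{lemma:local}.
The complement of~$b(V)$ is disjoint from~$b_q$ for all $q\in V$, but it does
not witness that $V$ is $\varepsilon$-separated.
So $\mu(a_q\wedge b(V))>\varepsilon$ for some $q\in V$, and
$d=a_p\wedge b(V)$ is as required.

For~(2) apply Lemma~\ref{lemma:local} to the given set~$Z$ and put
$d'=d\wedge a_p\wedge b(V)$.
Then $\mu(d\setminus d')\le\mu(d\setminus a_p)+\mu(d\setminus b(V))\le2\eta$.
\end{proof}

We come to the central step.
A section $\{p\in Z:\orpr xp\in A\}$ of a Luzin set may well be nowhere dense,
so there is no obvious reason for it to retain anything of the Luzin property.
The next lemma says that it almost always does.

\begin{lemma}\label{lemma:fubini}
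Let $Z$ be $(d,\eta)$-Luzin, where $2\eta<\mu(d)$.
For almost every~$x$ in~$a(Z)$ there is a $(d,2\eta)$-Luzin set~$Z'$ that
refines~$Z$ and satisfies $\{x\}\times Z'\subseteq A$.
The same is true with $b(Z)$ and~$B$ in place of $a(Z)$ and~$A$.
\end{lemma}

\begin{proof}
We treat both statements at once.
Let $S=A\cap(\Omega\times Z)$ and $e_p=a_p$, or
$S=B\cap(\Omega\times Z)$ and $e_p=b_p$, and let $e=\sup_{p\in Z}e_p$.
The set~$S$ is Borel in $\Omega\times Z$.
We give it a finer Polish topology with the same Borel sets, and we fix a
base $\{N_k:k\in\omega\}$ for that topology.
Each vertical section~$S_x$ is a closed subspace of~$S$.

Let $D=\{c\in\malg:c\le d,\ \mu(c)>2\eta\}$, and note that $d\in D$.
Call a subset~$N$ of~$S$ \emph{small} if there are Borel maps
$c_n:\Omega\to D$, for $n\in\omega$, such that for every $\orpr xp\in N$ there
is an~$n$ with $c_n(x)\wedge b_p=0$.
The small sets form a $\sigma$-ideal.
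Hence for each~$k$ there is a Borel set $E_k\subseteq\Omega$ of maximal
measure such that $N_k\cap(E_k\times Z)$ is small.
Put
$$
R=\bigcup_{k\in\omega}\bigl(N_k\cap(E_k\times Z)\bigr)
\quad\text{and}\quad
T=S\setminus R .
$$
Then $R$ is small, $T$ is Borel, and $T_x$ is closed in~$S_x$ for every~$x$.
So if $T_x$ is non-empty then it is a Polish set that refines~$Z$, and the
sets $(T\cap N_k)_x$ form a base for it.
The two claims below show that $Z'=T_x$ works for almost every~$x$ in~$e$.

\smallskip\noindent\emph{Claim 1.}
For each~$k$ and almost every~$x$: if $(T\cap N_k)_x$ is non-empty then
$\mu\bigl(d\setminus b((T\cap N_k)_x)\bigr)\le2\eta$.

Write $\beta(x)=b((T\cap N_k)_x)$.
For $w\in\malg$ and $t\ge0$ we have $\mu(w\wedge\beta(x))>t$ if and only if
there are finitely many points $p_1,\dots,p_m$ in $(T\cap N_k)_x$ with
$$
\mu\bigl(w\wedge(b_{p_1}\vee\dots\vee b_{p_m})\bigr)>t .
$$
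This is an analytic condition on~$x$.
Thus the functions $x\mapsto\mu(w\wedge\beta(x))$ are measurable, and hence so
are the functions $x\mapsto\mu(w\sdiff\beta(x))$.
As $\malg$ is separable the map~$\beta$ is measurable, and it agrees with a
Borel map outside a null set.

The set of~$x$ with $(T\cap N_k)_x\ne\emptyset$ is analytic too.
So if the claim fails then there is a Borel set~$E$ of positive measure on
which $\beta$ is Borel, such that $(T\cap N_k)_x\neq\emptyset$ and
$d\setminus\beta(x)\in D$ for all $x\in E$.
The map that equals $d\setminus\beta(x)$ on~$E$, and $d$ elsewhere, shows that
$T\cap N_k\cap(E\times Z)$ is small.
Since $R$ is small, so is $N_k\cap((E\cup E_k)\times Z)$.
But $E$ is disjoint from~$E_k$, because $(T\cap N_k)_x$ is empty for
$x\in E_k$.
This contradicts the maximality of~$\mu(E_k)$.

\smallskip\noindent\emph{Claim 2.}
For almost every~$x$ in~$e$ the set~$T_x$ is non-empty.

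The set of~$x$ with $T_x=\emptyset$ is co-analytic.
If the claim fails then this set contains a Borel set~$E$ with
$0<[E]\le e$.
Then
$$
W=\{p\in Z:[E]\wedge e_p\ne0\}
$$
is a non-empty open subset of~$Z$.

Let $\langle c_n:n\in\omega\rangle$ witness that $R$ is small.
For $n\in\omega$ and a non-empty clopen subset~$O$ of~$\Omega$ we form the
average
$$
h_{n,O}=\frac1{\mu(O)}\int_O\chi_{c_n(x)}\,d\mu(x),
$$
a Bochner integral in~$L^1(\mu)$, and we let $m_{n,O}=[\{h_{n,O}>\eta\}]$.
We have $0\le h_{n,O}\le\chi_d$, so that $m_{n,O}\le d$.
Furthermore
$$
2\eta<\int h_{n,O}\,d\mu\le\mu(m_{n,O})+\eta,
$$
so that $\mu(m_{n,O})>\eta$.
There are only countably many of these elements.

Let $p\in W$.
The set $E\cap S^p$ has positive measure, and $\orpr xp\in R$ for each of its
points~$x$.
Hence there is an~$n$ such that the Borel set
$H=\{x:c_n(x)\wedge b_p=0\}$ has positive measure.
By the density theorem there is a non-empty clopen set~$O$ with
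$\mu(O\setminus H)\le\eta\,\mu(O)$.
For every $w\le b_p$ we obtain
$$
\int_w h_{n,O}\,d\mu
=\frac1{\mu(O)}\int_{O\setminus H}\mu(w\wedge c_n(x))\,d\mu(x)
\le\eta\,\mu(w).
$$
This means that $h_{n,O}\le\eta$ almost everywhere on~$b_p$, that is,
$m_{n,O}\wedge b_p=0$.

We see that $W$ is covered by the countably many closed sets
$\{p:m_{n,O}\wedge b_p=0\}$.
By the Baire category theorem one of them contains a non-empty open subset~$V$
of~$Z$.
For the corresponding $n$ and~$O$ we have $m_{n,O}\le d\setminus b(V)$, and so
$\mu(d\setminus b(V))>\eta$.
This is impossible, as $Z$ is $(d,\eta)$-Luzin.
\end{proof}

We now have Luzin sets, we can split finitely many of them at one and the same
point of~$\Omega$, and we can repair the error that the splitting causes.
It remains to iterate this.

\begin{lemma}
There is a sequence $\langle x_n:n\in\omega\rangle$ in~$\Omega$ such that
$\langle g_{x_n}:n\in\omega\rangle$ has no convergent subsequence.
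\end{lemma}

\begin{proof}
Let $\eta_n=4^{-n}\varepsilon/64$.
By recursion we choose points $x_n\in\Omega$, elements $d_n\in\malg$, and, for
every finite binary sequence~$u$, a Polish set~$Z_u$ with a compatible
complete metric~$\rho_u$.
They will satisfy $\mu(d_0)>\frac34\varepsilon$ and, for $u\in2^n$,
\begin{enumerate}
\item $Z_u$ is $(d_n,\eta_n)$-Luzin,
\item $d_{n+1}\le d_n$ and $\mu(d_n\setminus d_{n+1})\le2^{n+3}\eta_n$,
\item $Z_{u0}$ and $Z_{u1}$ refine~$Z_u$,
\item $\{x_n\}\times Z_{u1}\subseteq A$ and $\{x_n\}\times Z_{u0}\subseteq B$,
\item $Z_u$ has $\rho_v$-diameter at most~$2^{-n}$ for every proper initial
      segment~$v$ of~$u$.
\end{enumerate}
Since $\sum_n2^{n+3}\eta_n=\varepsilon/4$, condition~(2) guarantees that
$\mu(d_n)>\varepsilon/2>2\eta_n$ throughout.

The first part of Lemma~\ref{lemma:exist} provides $d_0$ and~$Z_\emptyset$.
Suppose we have $d_n$ and the sets~$Z_u$ for $u\in2^n$.
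By~(1) the element
$$
d_n\wedge\bigwedge_{u\in2^n}\bigl(a(Z_u)\wedge b(Z_u)\bigr)
$$
has measure at least $\mu(d_n)-2^{n+1}\eta_n$, which is positive.
We can therefore choose a point~$x_n$ at which both conclusions of
Lemma~\ref{lemma:fubini} hold for all~$Z_u$ simultaneously.
This gives $2^{n+1}$ sets that are $(d_n,2\eta_n)$-Luzin and satisfy (3)
and~(4).

To each of them apply the second part of Lemma~\ref{lemma:exist}, with
$\theta=\eta_{n+1}$.
Every application removes a part of measure at most~$4\eta_n$ from~$d_n$.
We let $d_{n+1}$ be the meet of the remaining parts, so that (2) holds, as
does~(1) at level $n+1$.
Finally we shrink the new sets to non-empty open subsets that are small enough
for~(5); this is possible because they refine their predecessors.
The recursion is complete.

Let $y\in2^\omega$ and pick $p_n\in Z_{y\restr n}$ for each~$n$.
By~(5), for every~$k$ the sequence $\langle p_n:n>k\rangle$ is Cauchy
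in~$Z_{y\restr k}$ and hence converges there.
All these limits are equal to the limit~$p$ of the sequence in~$P$, and so
$p\in\bigcap_kZ_{y\restr k}$.
By~(4) and Lemma~\ref{lemma:borel} we have
$$
g_{x_n}(p)>s\ \text{ if }y(n)=1,
\qquad
g_{x_n}(p)<r\ \text{ if }y(n)=0 .
$$

Given an infinite subset~$J$ of~$\omega$, take a~$y$ that assumes both values
infinitely often on~$J$.
The subsequence $\langle g_{x_n}:n\in J\rangle$ diverges at the corresponding
point~$p$.
This proves the lemma and, since $L$ is sequentially compact,
Theorem~\ref{thm:main}.
\end{proof}

\end{document}
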